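\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\gt}{\mathfrak t}
\newcommand{\gG}{\mathfrak g}
\newcommand{\Div}{\operatorname{div}}

\begin{document}

\title[1D symmetry for analytic nonlinearities]{1D symmetry for semilinear PDEs with analytic nonlinearity and natural energy growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be any real analytic function and let $u$ be a bounded solution of $\Delta u=W'(u)$ in $\R^n$ whose Dirichlet energy in $B_R$ is $O(R^{n-1})$. We prove that $u$ is 1D if it is monotone and $n\le8$, or if it is stable and $n\le7$. Both dimensions are optimal.

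The potential may have several wells, these may be degenerate, and they need not be minima. In particular, Modica's estimate is not available and the layers of the solution may interact at long range.

Both results follow from a third one: up to dimension $8$, a stable solution with this energy growth is 1D as soon as one of its limit interfaces is a hyperplane, of any multiplicity.
\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

We write $x=(x',x_n)\in\R^{n-1}\times\R$ and $u_i=\partial_iu$. The symbols $\nabla'$, $\Delta'$ and $B'_r$ refer to the variable $x'$. We consider
\begin{equation}\label{PDE}
u\in C^2(\R^n)\cap L^\infty(\R^n),\qquad \Delta u=W'(u)\ \text{ in }\R^n.
\end{equation}
Throughout, $W\in C^{2,\alpha}_{loc}(\R)$ has critical points of finite order. That is, if $W'(c)=0$, then there are a real number $m\ge2$ and $a_\pm\ne0$ such that
\begin{equation}\label{H}
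W''(c\pm t)=(a_\pm+o(1))\,t^{m-2}\qquad\text{as }t\searrow0.
\end{equation}
This holds for every nonconstant real analytic $W$, and for $W(t)=|1-t^2|^m$ with $m\ge2$. If $m>2$ we call $c$ degenerate and set
\[
\beta:=\frac2{m-2},\qquad p:=m\beta=2\beta+2,\qquad \gamma:=\frac2{p+1}\in\Big(0,\frac23\Big).
\]
If $m=2$ we set $\gamma:=0$.

The solution is \emph{stable} if $\mathcal Q(\varphi):=\int|\nabla\varphi|^2+W''(u)\varphi^2\ge0$ for all $\varphi\in C^1_c(\R^n)$. It is \emph{monotone} if $u_n>0$, and in this case it is stable, see \cite{AAC}. It is \emph{1D} if it is a function of $e\cdot x$ for some $e\in S^{n-1}$. Our energy bound is
\begin{equation}\label{EB}
\int_{B_R}|\nabla u|^2\le CR^{n-1}\qquad\text{for all }R\ge1.
\end{equation}
A \emph{limit interface} of $u$ is the support of a weak limit of the measures $R\,|\nabla u(Rx)|^2dx$ along a sequence $R\to\infty$.

\section{Introduction}

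De Giorgi \cite{DG} stated his conjecture for $W(t)=(1-t^2)^2/4$. The proofs in low dimension do not use the form of the potential, which leads to the following problem.

\begin{question}\label{Q}
For a general potential, is a solution of \eqref{PDE} 1D when it is monotone and $n\le8$, or stable and $n\le7$?
\end{question}

The stable part is usually attributed to Dancer, see \cite{LWWW}. For arbitrary $W$ the answer is positive for monotone solutions when $n\le3$, and for stable solutions when $n=2$, or when $n=3$ and \eqref{EB} holds \cite{GG,BCN,AC,AAC}. There are also Liouville theorems for classes of potentials without transition layers \cite{DF,LWWW}.

In higher dimension, research has concentrated on two nondegenerate wells. Savin \cite{S} treated minimizers and monotone solutions with limits $\pm1$. Farina and Valdinoci \cite{FV} proposed replacing minimality with an energy bound and with information on the limit interface, and obtained the symmetry of monotone solutions whose interface is not vertical. Under an energy bound, stable solutions were classified by Florit-Simon and Serra \cite{FS} for $n=4$, and by Liu, Luo, Wang, J.~Wei, Y.~Wei and Wu \cite{L2} for $n\le7$. The latter paper is the closest to ours. There, $W\ge0$ has exactly three critical points, all nondegenerate, and $u$ takes values between the two wells. For the quartic potential the energy bound has been removed: see \cite{L1,CFFFS} for stable solutions in $\R^3$, and the preprint \cite{OAI} for the full range of dimensions.

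We answer Question \ref{Q}, under \eqref{EB}, for all potentials that satisfy \eqref{H}, hence for all real analytic nonlinearities.

\begin{theorem}\label{T1}
Let $n\le8$ and let $u$ be a monotone solution of \eqref{PDE} satisfying \eqref{EB}. Then $u$ is 1D.
\end{theorem}

\begin{theorem}\label{T2}
Let $n\le7$ and let $u$ be a stable solution of \eqref{PDE} satisfying \eqref{EB}. Then $u$ is 1D.
\end{theorem}

The examples of \cite{dPKW} in $\R^9$ and of \cite{LWW} in $\R^8$ satisfy \eqref{EB}, so neither dimension can be raised. We do not remove \eqref{EB}, and we do not treat critical points of infinite order. Both theorems are consequences of the next one.

\begin{theorem}\label{T3}
Let $n\le8$ and let $u$ be a stable solution of \eqref{PDE} satisfying \eqref{EB}. If one limit interface of $u$ is contained in a hyperplane, then $u$ is 1D.
\end{theorem}

Three phenomena arise here that are absent for two nondegenerate wells. First, two layers at distance $h$ across a degenerate well interact with a force $h^{-p}$, where $p$ may be close to $2$. (For such wells even the density estimates for minimizers are delicate, see \cite{DFV}.) Second, layers of different types may be stacked, and then they repel each other. Third, $W$ may lie below the level of the wells on part of the range of $u$, so that Modica's estimate \cite{Mod} and the sliding method cannot be used.

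For these reasons we do not approximate $u$ by a sum of profiles. We work with the function $P=W(u)-|\nabla u|^2/2$, which plays the role of a pressure: its jump across a layer is the mean curvature of the layer. Most estimates are then made on vertical lines, with errors controlled by stability. The proof that there is only one layer ends with the inequality
\[
(2-\gamma)(n-3+\gamma)>(n-3)^2/4,
\]
and $n=8$ is the largest dimension in which this holds for all $\gamma\in[0,2/3)$.

Several ingredients come from earlier work. The geometric form of stability is due to \cite{SZ}. The study of the limit varifold follows \cite{HT,TW} and rests on \cite{Wic}. The powers used as test functions near a well are those of Farina \cite{Far}. The use of the interaction between layers in the stability inequality is due to Wang and Wei \cite{WW}. The final comparison of radial averages with Hardy's inequality is used, for exponential interactions, in \cite{L2}. The treatment of a single layer is an excess decay argument in the spirit of \cite{All,Wan}.

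Section \ref{S2} contains the energy estimates, the description of the limit varifold and the deduction of Theorems \ref{T1} and \ref{T2} from Theorem \ref{T3}. In Section \ref{S3} we show that a flat limit interface is approached at a polynomial rate. Theorem \ref{T3} is proved in Section \ref{S4}.

\section{Energy estimates and the limit varifold}\label{S2}

Adding dummy variables, we take $n=8$ from now on. We suppose that $u$ is a nonconstant stable solution of \eqref{PDE} satisfying \eqref{EB}. Constants may depend on $u$ and $W$, and $\eps$ denotes a positive exponent that may decrease from line to line. The derivatives of $u$ up to order three are bounded. Locally uniform limits of translates of $u$ are stable solutions, which we call \emph{limit solutions}.

\subsection{Consequences of stability}

We set
\[
w:=|\nabla u|,\quad \nu:=\frac{\nabla u}{w},\quad \mu:=w^2dx,\quad \A:=w|\nabla\nu|,\quad P:=W(u)-\frac{w^2}2,
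\]
with $\A:=0$ where $w=0$. Since $w^2\A^2=\sum_{i<j}|u_i\nabla u_j-u_j\nabla u_i|^2$, the function $w\A$ is Lipschitz. Direct computations give
\begin{gather}
\Div(w^2I-\nabla u\otimes\nabla u)=-\nabla P,\label{stress}\\
|\nabla P|+|\partial_k(u_i^2)-\partial_i(u_iu_k)|\le Cw\A,\label{dP}
\end{gather}
and $|\partial_nw-W'(u)\nu_n|\le C\A$ where $w>0$. Hence, for $\chi\in C^1(S^{n-1})$ and compactly supported vector fields $X$,
\begin{equation}\label{var}
\Big|\int\chi(\nu)\,(\Div X-\nu\cdot DX\,\nu)\,d\mu\Big|\le C_\chi\int|X|\,w\A.
\end{equation}
By stability there is $\phi>0$ with $\Delta\phi=W''(u)\phi$, and $|\nabla\phi|\le C\phi$ by Harnack's inequality. Let
\[
Z:=\nabla w-w\nabla\log\phi,\qquad \G:=|D^2u-\nabla u\otimes\nabla\log\phi|,
\]
so that $\G^2=\A^2+|Z|^2$ almost everywhere.

\begin{lemma}
For every compactly supported Lipschitz function $\eta$ and every $e\in S^{n-1}$,
\begin{gather}
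\int\A^2\eta^2+|\eta Z+w\nabla\eta|^2=\int|\nabla\eta|^2d\mu,\qquad \int\G^2\eta^2\le4\int|\nabla\eta|^2d\mu,\label{SZ}\\
\int\A^2\eta^2\le C\int|\nu-e|^2|\nabla\eta|^2d\mu,\label{Cac}\\
\int\A^2\eta^2\le C\Big(\int|\nabla'u|^2|\nabla\eta|^2\Big)^{1/2}\Big(\int|\nabla\eta|^2d\mu\Big)^{1/2}.\label{EN}
\end{gather}
\end{lemma}

\begin{proof}
The components of $\psi:=\nabla u/\phi$ solve $\Div(\phi^2\nabla\psi_i)=0$. Testing with $\psi_i\eta^2$ gives $\int\phi^2|\nabla\psi_i|^2\eta^2\le4\int u_i^2|\nabla\eta|^2$ and $\int\G^2\eta^2=-2\int\eta wZ\cdot\nabla\eta$. This proves \eqref{SZ}.

Next, $\A^2\le C\phi^2(|\nabla\psi'|^2+|\nu'|^2|\nabla\psi_n|^2)$. The function $|\psi'|\arctan(\psi_n/|\psi'|)$ is Lipschitz in $\psi$, is bounded by $2|\psi'|$, and has derivative $|\nu'|^2$ with respect to $\psi_n$. Multiply it by $\eta^2$ and use it to test the equation of $\psi_n$. The Cauchy--Schwarz inequality then gives \eqref{EN}.

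Finally, by \eqref{SZ} and the equation of $u_e:=\partial_eu$,
\[
0\le\mathcal Q\big((w-u_e)\eta\big)=\int(w-u_e)^2|\nabla\eta|^2-\A^2\eta^2+2w^2\eta\,\nabla(\nu\cdot e)\cdot\nabla\eta .
\]
Since $w|\nabla(\nu\cdot e)|\le|\nu-e|\A$, we obtain \eqref{Cac}.
\end{proof}

We also use \cite[Lemma 2.1]{CFRS}: if $3\le n\le9$, an entire stable solution $U$ of a semilinear equation with locally Lipschitz nonlinearity, of any sign, satisfies
$\int_{B_r}|x|^{-n}(x\cdot\nabla U)^2\le Cr^{2-n}\int_{B_{2r}}|\nabla U|^2$. In particular,
\begin{equation}\label{CFRS}
\text{if }\int_{B_r}|\nabla U|^2=o(r^{n-2}),\text{ then $U$ is constant.}
\end{equation}

\subsection{Wells, layers and density estimates}

Let $\bar P$ be the mean of $P$ on $B_r(x)$. By \eqref{dP}, \eqref{SZ} and the Sobolev inequality,
\begin{equation}\label{Sob}
\|P-\bar P\|_{L^{n/(n-1)}(B_r(x))}\le Cr^{-1}\mu(B_{2r}(x)).
\end{equation}
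By \eqref{EB}, $\bar P$ has a limit as $r\to\infty$, which does not depend on $x$. Adding a constant to $W$, \emph{we assume that this limit is zero}.

A \emph{well} is a point $c\in[\inf u,\sup u]$ with $W(c)=W'(c)=0\le W''(c)$. There are finitely many wells, and $W$ may be negative near a degenerate one. We fix a small $\delta>0$ and set
\[
\T:=\{x:\ |u(x)-c|\ge\delta\text{ for every well }c\},\qquad d(x):=1+\operatorname{dist}(x,\T).
\]

\begin{lemma}\label{Ltail}
There is $\theta_o\in(1/2,1)$ with the following property. Let $c$ be a well, $v:=(u-c)^+$ or $v:=(c-u)^+$, and $\theta\in\{\theta_o,1\}$. Then
\[
\int_{\{0<v<\delta\}}v^{2\theta-2}(w^2+v^m)\eta^2\le C\int_{\{\delta\le v\le2\delta\}}\eta^2+C\int_{\{v\le2\delta\}}v^{2\theta}|\nabla\eta|^2 .
\]
\end{lemma}

\begin{proof}
Write $\Delta v=g(v)$ in $\{v>0\}$. Let $\zeta:=\eta\chi(v)$, where $\chi=1$ on $[0,\delta]$ and $\chi=0$ beyond $2\delta$. Testing with $v^{2\theta-1}\zeta^2$, regularized at $v=0$, we get
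\[
(2\theta-1)\int v^{2\theta-2}|\nabla v|^2\zeta^2+\int g(v)v^{2\theta-1}\zeta^2\le2\int v^{2\theta-1}|\nabla v|\,|\zeta\nabla\zeta|.
\]
If $g>0$ this is enough. Otherwise $m>2$, and stability, tested with $v^\theta\zeta$, gives
\[
(m-1-\varkappa)\int|g(v)|v^{2\theta-1}\zeta^2\le(\theta^2+\varkappa)\int v^{2\theta-2}|\nabla v|^2\zeta^2+C\int v^{2\theta}|\nabla\zeta|^2,
\]
where $\varkappa$ is as small as we wish if $\delta$ is small. The two inequalities give the result when $\theta^2<(m-1)(2\theta-1)$, which holds for $\theta$ near $1$.
\end{proof}

\begin{lemma}\label{Lup}
For all $x\in\R^n$ and $1\le r\le R$,
\begin{gather*}
\mu(B_r(x))\le Cr^{n-1},\qquad \int_{B_r(x)}|P|\le Cr^{n-1-\eps},\\
r^{1-n}\mu(B_r(x))\le R^{1-n}\mu(B_R(x))+Cr^{-\eps}.
\end{gather*}
\end{lemma}

\begin{proof}
All balls are centered at $x$. Take $\Lambda$, independent of $x$, with $\limsup_{r\to\infty}r^{1-n}\mu(B_r)<\Lambda/2$. Let $r_x\ge1$ be the least number such that $\mu(B_r)\le\Lambda r^{n-1}$ for $r\ge r_x$. Let $r\ge r_x$ be large and $\tau:=r^{-1/2}$. Applying \eqref{Sob} at the radii $2^jr$, we find $\|P\|_{L^{n/(n-1)}(B_r)}\le Cr^{n-2}$, whence
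\[
\int_{B_r\cap\{|P|>\tau\}}|P|\le Cr^{n-1}(\tau r)^{-1/(n-1)}.
\]
Consider the points $z\in\T$ at which $|P|\le\tau$, or at which $u$ is within $2\delta$ of a well. By compactness and unique continuation, $\mu(B_1(z))\ge1/C$ at these points. So they fill a volume at most $Cr^{n-1}$ in $B_{2r}$. This takes care of $\T\cap\{|P|\le\tau\}$, and bounds the right side in Lemma \ref{Ltail} by $Cr^{n-1}$. Outside $\T$ we use $|P|\le C(w^2+v^m)$ where $v^m\le\sqrt\tau$, and $\tau\le\sqrt\tau\,v^m$ elsewhere. Lemma \ref{Ltail} with $\theta=\theta_o$ then proves the second estimate for $r\ge r_x$.

By \eqref{stress}, $\frac{d}{dr}\big(r^{1-n}\int_{B_r}(w^2+P)\big)\ge r^{-n}\int_{B_r}P$. The third estimate follows for $r\ge r_x$. It gives $r^{1-n}\mu(B_r)\le\Lambda/2+Cr^{-\eps}$, and so $r_x\le C$.
\end{proof}

These estimates pass to limit solutions. Hence a constant limit solution is a well. A nonconstant 1D limit solution has $P=0$ and, being stable, is strictly monotone. We call it a \emph{layer}. Its range is one of finitely many intervals $I_k$ whose ends are wells and in which $W>0$. Let $t_k$ be the midpoint of $I_k$ and $\sigma_k:=\int_{I_k}\sqrt{2W}$.

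A point $x\in\T$ is \emph{$L$-good} if $u$ is within $1/L$ of a layer in $C^2(B_L(x))$, and \emph{$L$-bad} otherwise. A solution with $\A=0$ in a ball is 1D, by unique continuation for its derivatives. So, by compactness, $\int_{B_1(x)}w^2\A^2\ge1/C_L$ at $L$-bad points. Therefore, for $r\ge1$,
\begin{equation}\label{bad}
\begin{gathered}
\text{the $L$-bad points of $B_r(x)$ are covered by}\\
C_L\int_{B_{r+1}(x)}\A^2\le C_Lr^{n-3}\ \text{ unit balls.}
\end{gathered}
\end{equation}
We fix a large $L_o$. At an $L_o$-good point we have
\begin{equation}\label{ptw}
|\nabla\nu(x)|^2\le C\int_{B_1(x)}\A^2.
\end{equation}
This follows from Poincar\'e's inequality and from interior estimates for the derivatives of $u$ in the directions orthogonal to the mean of $\nu$.

For a degenerate well $c$, let $\mathcal O_c:=\{|u-c|<\delta,\ W(u)<0\}$. On a side of $c$ on which $W<0$, the points with $\delta\le|u-c|\le2\delta$ are $L_o$-bad. So Lemma \ref{Ltail} and Young's inequality give
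\begin{equation}\label{over}
\int_{\mathcal O_c\cap B_r}w^2+|u-c|^m\le C\int_{B_{3r}}\A^2+Cr^{n-p}.
\end{equation}

\begin{lemma}\label{Llow}
The set $\T$ is nonempty, and $\mu(B_r(x))\ge r^{n-1}/C$ for $x\in\T$ and $r\ge1$. Where $|u-c|<\delta$, with $c$ a well, we have
\[
|u-c|+d\,w\le Cd^{-\beta}\quad\text{if }m>2,\qquad |u-c|+w\le C_\varkappa e^{-(\lambda_c-\varkappa)d}\quad\text{if }m=2,
\]
where $\lambda_c:=\sqrt{W''(c)}$ and $\varkappa>0$ is arbitrary.
\end{lemma}

\begin{proof}
We claim that a nonconstant limit solution has $L$-good points for every $L$. Otherwise, its set $\T$ has volume $O(r^{n-3})$ in $B_r$. Lemma \ref{Ltail} gives first $\int_{B_r\cap\{v\le2\delta\}}v^2=o(r^n)$ and then $\mu(B_r)=o(r^{n-2})$, against \eqref{CFRS}.

By Lemma \ref{Lup}, the density at infinity of a nonconstant limit solution is therefore bounded below. If $r_j^{1-n}\mu(B_{r_j}(x_j))\to0$ with $x_j\in\T$, the same lemma shows that a limit of $u(x_j+\cdot)$ contradicts this.

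The claim also shows that $u-c\to0$ as $d\to\infty$. If $m=2$ we conclude with a barrier. If $m>2$ and $d^\beta|u-c|$ is unbounded, the doubling lemma of \cite{PQS} produces a bounded entire stable solution $V\not\equiv0$ of the homogeneous equation determined by \eqref{H}. Lemma \ref{Ltail} holds for $V$ with $\delta=\infty$. As above, it gives $\int_{B_r}|\nabla V|^2=o(r^{n-2})$, so that $V\equiv0$, a contradiction. The bounds on $w$ follow from interior estimates.
\end{proof}

We fix $\beta_o\in(0,1/2)$ smaller than all the exponents $\beta$. Then
\begin{equation}\label{decay}
w^2+|W(u)|\le Cd^{-2-2\beta_o},\qquad |\{d\le t\}\cap B_r(x)|\le Ctr^{n-1}\quad(t,r\ge1).
\end{equation}
The second bound comes from the two density estimates and a covering.

\subsection{The limit varifold}

Let $\Sigma_k$ be the set $\{u=t_k\}$ with balls of radius between $1$ and $2$ around the $L_o$-bad points removed, and let $\Sigma:=\bigcup\Sigma_k$. By \eqref{bad} and \eqref{ptw} we can choose these balls so that, in any ball of radius $r\ge1$,
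\begin{equation}\label{Sig}
\HH^{n-1}(\Sigma)\le Cr^{n-1},\qquad \HH^{n-2}(\partial\Sigma)+\int_\Sigma|\nabla\nu|^2\le Cr^{n-3}.
\end{equation}
We use the following results of Wickramasekera \cite[Theorems 3.1 and 3.3]{Wic}. Consider the stationary integral $7$-varifolds in $\R^8$ that have stable regular part and have no tangent cone supported on three or more half-hyperplanes with a common boundary. Their singular sets are discrete. If a sequence of them converges in an open set to a hyperplane with multiplicity, then the supports converge smoothly there.

\begin{proposition}\label{Pvar}
Let $x_j\in\R^n$ and $r_j\to\infty$, and rescale $B_{r_j}(x_j)$ to $B_1$. Along a subsequence, each $\Sigma_k$ converges to a stationary integral varifold $V_k$. The varifold with weight $r_j^{1-n}\mu$ and tangent planes $\nu^\perp$ converges to $\sum\sigma_kV_k$, and $\T$ converges locally in Hausdorff distance to its support. Moreover, $V:=\sum V_k$ belongs to the class just described.
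\end{proposition}

\begin{proof}
By \eqref{Sig} and Allard's compactness theorem \cite{All}, $V_k$ is integral and its first variation is given by a mean curvature $H_k\in L^2_{loc}$. By \eqref{bad} and \eqref{decay}, all but a small fraction of $\mu$ lies close to $L$-good points, with $L$ arbitrarily large. This identifies the limit of $\mu$. The convergence of $\T$ follows from Lemma \ref{Llow} and \eqref{decay}. By \eqref{stress} and Lemma \ref{Lup}, $\sum\sigma_kV_k$ is stationary. The mean curvatures of two integral varifolds agree almost everywhere on the set where both have positive density \cite{Men}. Hence $H_k=0$ for all $k$.

Every level $t\in I_k$, trimmed in the same way, has the same limit $V_k$. We use \eqref{SZ}, the coarea formula and the lower semicontinuity of the $L^2$ norm of the second fundamental form $A$ (see \cite{Hut}). We obtain $\int|A|^2\eta^2\le\int|\nabla\eta|^2$ with respect to the limit of $\mu$. The density is constant on each component of the regular part. Taking $\eta$ constant along the normals, we see that the regular part is stable.

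We exclude half-hyperplanes by slicing, as in \cite{TW}. A tangent cone of $V$ is again a limit of the same kind. So suppose that $V$ is supported on $\Gamma\times\R^{n-2}$, where $\Gamma\subset\R^2$ consists of at least three rays. By \eqref{dP}, the integrals of $u_1^2+u_2^2$ against a test function on the planes $\R^2\times\{z\}$ are, after rescaling, bounded in $BV$ as functions of $z$. So they converge in $L^1_{loc}$. By \eqref{bad}, \eqref{Sig} and Fubini's theorem, we can then choose planes with these properties in the unit disc:
\begin{itemize}
\item they miss the removed balls;
\item their sections of $\Sigma$ approach every ray of $\Gamma$, at points where $\nu_1^2+\nu_2^2\to1$;
\item along the sections, $\int(1+|A|^2)\le C$ and $\int(1-\nu_1^2-\nu_2^2)\to0$.
\end{itemize}
The curves through those points have no endpoints and are bounded in $W^{2,2}$. They converge in $C^1$ to curves contained in $\Gamma$, hence to straight lines. Two of these lines are transversal. So two of the curves meet with different normals $\nu$, which is impossible.
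\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}, assuming Theorem \ref{T3}]
In both cases we may suppose that $n=8$ and $u_8\ge0$. Take $x_j=0$ in Proposition \ref{Pvar}. By Lemma \ref{Lup} the limit has constant density ratios, so it is a cone. Its singular set is discrete, so its link is smooth. The link is connected by Frankel's theorem. Let $N$ be a unit normal.

We claim that $N_8$ does not change sign. Near a regular point, apply \eqref{var} with $\chi=1$ near $N$ and $\chi=0$ near $-N$. It follows that the density of the limit of $\chi(\nu)\mu$ is in $W^{1,2}$. Since $\nu_8\ge0$, this density is a positive constant on $\{N_8>0\}$ and vanishes on $\{N_8<0\}$. As $N_8$ is analytic, the claim follows.

Integrating $\Delta N_8+|A|^2N_8=0$ on the link, we get that $A\equiv0$ or $N_8\equiv0$. In the second case the cone is invariant under translations in $x_8$, so its vertex is regular. In both cases the cone is a hyperplane, and Theorem \ref{T3} applies.
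\end{proof}

\emph{From now on we assume that a limit interface is a hyperplane.} Let
\begin{gather*}
E(x,r):=\min_{e\in S^{n-1}}r^{1-n}\int_{B_r(x)}\big(1-(\nu\cdot e)^2\big)\,d\mu,\\
\omega(r):=\sup\{E(x,t):x\in\T,\ t\ge r\}.
\end{gather*}

\begin{corollary}\label{Cflat}
Every limit in Proposition \ref{Pvar} consists of at most $C$ parallel hyperplanes. In particular, $\omega(r)\to0$ as $r\to\infty$.
\end{corollary}

\begin{proof}
The set of all limits is compact. By \cite{Wic} there is $\varkappa>0$ such that every limit with excess at most $\varkappa$ in $B_1$ is smooth, with $|A|\le1$, in $B_{1/2}$. Its sheets are disjoint, so its excess in $B_\theta$ is at most $C\theta\le\varkappa/2$, for a small fixed $\theta$. Thus, for $r\ge C$ and every $x$, $E(x,r)\le\varkappa$ implies $E(x,\theta r)\le\varkappa$. For each $x$ this iteration can be started at arbitrarily large radii. So every limit has excess at most $\varkappa$ in arbitrarily large balls, and $A\equiv0$.
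\end{proof}

\section{Decay of the excess from a flat limit interface}\label{S3}

\subsection{Geometric analysis along vertical lines}

Given a large number $\ell$, we call $x\in\T$ \emph{regular} if $w\A\le\ell^{-5}$ in $B_\ell(x)$. Regular points are $L$-good, with $L\to\infty$ as $\ell\to\infty$. Since $w\A$ is Lipschitz, for $r\ge2\ell$,
\begin{equation}\label{irr}
\begin{gathered}
\text{the irregular points of $B_r(x)$ are covered by}\\
C\ell^{50}\int_{B_{2r}(x)}\A^2\ \text{ balls of radius }\ell.
\end{gathered}
\end{equation}
The \emph{shadow} of these points is the projection on $\R^{n-1}$ of the concentric closed balls of radius $4\ell$. Its measure, and the $\HH^{n-2}$ measure of its boundary, are at most $C\ell^{60}\int_{B_{2r}(x)}\A^2$.

\begin{lemma}\label{Lcore}
Suppose that all the points of $\T\cap B_{2\ell}(z)$ are regular.
\begin{itemize}
\item[(i)] If $W(u(z))\le\ell^{-1/2}$, then $w^2+|W(u)|\le C\ell^{-\eps}d^{-2-\beta_o}$ at $z$.
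\item[(ii)] If $W(u(z))>\ell^{-1/2}$, then $u(z)$ belongs to some $I_k$. Moreover, $\Sigma_k$ contains a disc of radius $\ell/2$, centered within $C\ell^{1/4}$ of $z$, in whose unit neighborhood $|\nu-\nu(z)|\le\ell^{-2}$.
\item[(iii)] If in addition $|\nu_n(z)|\ge1/2$, call \emph{core} the maximal vertical segment through $z$ on which $W(u)>\ell^{-1/2}$. It has length at most $C\ell^{1/4}$ and meets $\Sigma_k$ once. On it, $u$ is strictly monotone, $|P|\le1/\ell$, and
\[
\int|u_n|w\,dx_n=\sigma_k+O(\ell^{-1/4}),\qquad \operatorname{osc}\nu\le\min\Big\{\ell^{-2},\ \ell\Big(\int\A^2dx_n\Big)^{1/2}\Big\}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{dP} and Lemma \ref{Lup}, $|P|\le1/\ell$ within distance $\ell$ of a regular point. So in case (i) we have $w^2+|W(u)|\le C\ell^{-1/2}$, and we interpolate with \eqref{decay}.

In case (ii), $d(z)\le C\ell^{1/4}$. In $B_{3\ell/4}(z)\cap\{W(u)\ge\ell^{-1/2}\}$ we have $w^2=2W(u)(1+O(\ell^{-1/2}))$ and $|\nabla\nu|\le\ell^{-4}$. Moving in the direction $\pm\nu(z)$, away from the nearest well, we reach $\T$ within distance $C\ell^{1/4}$. The point reached is good, so $u(z)$ lies in some $I_k$. The other statements follow from these two estimates and from $|\nabla\nu|=\A/w$.
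\end{proof}

Let a vertical line be disjoint from the shadow. A \emph{gap} is the segment between two consecutive cores. It is \emph{attractive} if $\nu_n$ has opposite signs on the two cores, and \emph{repulsive} otherwise.

\begin{lemma}\label{Lkink}
Let $I$ be an attractive gap on which $|u-c|<\delta$, for a well $c$, and let $|\nu_n|\ge9/10$ at its ends. Let $\gt\ge\int_I(w^2+|W(u)|)$ and $\gG\ge\int_I\G^2$. Then, on $I$,
\[
|P|\le C\big(\sqrt{\gt\gG}+\gG^{m/(2m-2)}\big).
\]
\end{lemma}

\begin{proof}
Suppose that $\pi:=\max_I|P|$ exceeds $K$ times the bracket, with $K$ large. By \eqref{dP}, $|P|\ge\pi/2$ on $I$. Hence $|I|\le C\gt/\pi$, and $w^2\ge\pi$ at the ends of $I$. Put $f:=\pi^{1-1/m}$, so that $\gG\le f^2/K$.

On $I\cap\{w^2<\pi/2\}$, $W(u)$ is comparable to $P$, and so $|W'(u)|$ is comparable to $f$. Also, $W'(u)$ has one sign on this set. Indeed, if $P>0$, then $u$ cannot reach $c$. If $P<0$, then $u$ lies on the only side of $c$ where $W<0$.

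Let $\varkappa$ be a small constant. Let $I'$ be the maximal initial part of $I$ on which $w\ge\varkappa f$ and $|\nu_n|\ge1/2$, and let $S:=I'\cap\{w^2<\pi/2\}$. We integrate the derivative of $(1/w-\sqrt{2/\pi})^+$ on $I'$ and use $\partial_nw=W'(u)\nu_n+O(\A)$. We get
\[
f\int_Sw^{-2}\le\frac C{\varkappa f}+\frac{C\sqrt{\gG}}{\varkappa f}\Big(\int_Sw^{-2}\Big)^{1/2}.
\]
Therefore $\int_{I'}w^{-2}\le C_\varkappa(f^{-2}+\gt\pi^{-2})$. The oscillation of $\nu$ on $I'$ is then at most $(\gG\int_{I'}w^{-2})^{1/2}\le C_\varkappa K^{-1/2}$.

Since $\nu_n$ changes sign in $I$, the segment $I'$ must end at a point where $w=\varkappa f$. Within distance $\varkappa$ of this point we have $w\le C\varkappa f$. There, $\G\ge|W'(u)|/C-Cw\ge f/C$. So $\gG\ge\varkappa f^2/C$, which is false for large $K$.
\end{proof}

\begin{lemma}\label{Lline}
Let $x\in\Sigma_k$ with $|\nu_n(x)|\ge1/2$, and let $e=\pm e_n$. Suppose that $u(x+te)$ initially moves toward a degenerate end $c$ of $I_k$, and that $w^2+|W(u)|\le C(1+t)^{-p}$ for $0\le t\le R$. Let $b:=\int_0^R\A^2dt$. There is $\varkappa>0$ such that, for $1+t\le\varkappa R$,
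\[
w^2|\nu-\nu(x)|^2\le C(1+t)\,b.
\]
If also $(1+t)^{p+1}b\le\varkappa$, then $u\in I_k$ and $w^2\ge W(u)\ge(1+t)^{-p}/C$.
\end{lemma}

\begin{proof}
Under both restrictions on $t$, \eqref{dP} gives
\[
|P|\le CR^{-p}+C(1+t)^{(1-p)/2}\sqrt b\le C\sqrt\varkappa\,(1+t)^{-p}.
\]
As long as $W(u)\ge c_1(1+t)^{-p}$, we thus have $W(u)\le w^2\le4W(u)$ and $|\nu-\nu(x)|\le C(1+t)^{(p+1)/2}\sqrt b\le1/4$. So $u$ moves toward $c$ with speed at most $2\sqrt{W(u)}$. This gives $W(u)\ge2c_1(1+t)^{-p}$, if $c_1$ is small depending only on $W$. By continuity the estimates persist. When $(1+t)^{p+1}b>\varkappa$, we simply have $w^2\le C(1+t)b$.
\end{proof}

\subsection{A polynomial rate of flatness}

We will use the following consequence of the relative isoperimetric inequality:
\begin{equation}\label{iso}
\begin{gathered}
\text{if $\Gamma$ is closed and $\HH^{n-2}(\Gamma)\le\tau t^{n-2}$, then one component}\\
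\text{of $B_t'\setminus\Gamma$ covers all but a fraction $C\tau$ of $B'_t$.}
\end{gathered}
\end{equation}
The \emph{pattern} of a set of crossings of $\Sigma$ by a vertical line is the ordered list of their types $k$ and of the signs of $\nu_n$.

\begin{proposition}\label{Pone}
There is $\varkappa>0$ with the following property. If $s$ is large, $s^{-\varkappa}\le\lambda\le\varkappa$ and $\omega(\lambda s)\log^2\lambda\le\varkappa$, then $E(x,\lambda^\varkappa s)\le C\lambda^\varkappa$ for all $x\in\T$.
\end{proposition}

\begin{proof}
Let $x=0$ and let $e_n$ be optimal for $E(0,10s)$. By Corollary \ref{Cflat} there is a cylinder $\mathcal C:=B'_{2s}\times(y_-,y_+)$, with $2s<\pm y_\pm<3s$, on whose top and bottom $d\ge s/C$. We take $\ell:=s^{1/200}$. If $\varkappa$ is small, the negative powers of $s$ that occur below are at most $\lambda$.

\emph{Step 1. The tilted part.} We claim that
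\begin{equation}\label{tilt}
\mu\big(\mathcal C\cap\{|\nu'|\ge1/6\}\big)\le C\lambda s^{n-1}.
\end{equation}
By \eqref{irr}, \eqref{decay} and Lemma \ref{Lcore}(i), only the points $z$ of Lemma \ref{Lcore}(ii) matter. Let $0\le\chi\le1$, with $\chi(\nu)=1$ for $|\nu'|\ge1/8$ and $\chi(\nu)=0$ for $|\nu'|\le1/16$. Let $M(t):=\int_{B_t(z)}\chi(\nu)d\mu$.

If $|\nu'(z)|\ge1/6$, then $M(\ell)\ge\ell^{n-1}/C$. By the lower density bound, the optimal directions of comparable overlapping balls centered on $\T$, of radius at least $\lambda s$, differ by at most $C\sqrt{\omega(\lambda s)}$. Hence $M(\lambda s)\le C\varkappa(\lambda s)^{n-1}$. On the other hand, \eqref{var} gives $(t^{1-n}M)'\ge-Ct^{1-n}\int_{B_t(z)}w\A$. So there is $t\in(\ell,\lambda s)$ with $M(t)\le C\lambda s\int_{B_t(z)}w\A$. Since $\int_{B_{5s}}w\A\le Cs^{n-2}$, Besicovitch's theorem gives \eqref{tilt}. The same bound holds in a slightly larger cylinder.

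\emph{Step 2. The sheets.} By \eqref{tilt}, \eqref{Sig} and the coarea formula, there is $\theta\in(1/5,1/4)$ with $\HH^{n-2}(\Sigma\cap\mathcal C\cap\{|\nu'|=\theta\})\le C\sqrt\lambda\,s^{n-2}$. Remove from $B'_{2s}$ the projection of this set and the shadow of the irregular points of $B_{5s}$. Let $\Omega$ be the component given by \eqref{iso}.

In this proof we count only the crossings with $|\nu'|<\theta$, and their cores. Over $\Omega$ they have a constant pattern. They form graphs $y_1<\dots<y_Q$, with $Q\le C$, whose constants $\sigma_k$ we relabel as $\sigma_1,\dots,\sigma_Q$.

For $x'\in\Omega$, let $\gG(x')$ be the integral of $\G^2$ on $\{x'\}\times(y_-,y_+)$. Let $\gt(x')$ be the integral of $w^2+|W(u)|$ on the part of this segment outside the cores. By \eqref{SZ}, \eqref{tilt} and Lemma \ref{Lcore},
\begin{equation}\label{gt}
\int_\Omega\gG\le Cs^{n-3},\qquad\int_\Omega\gt\le C\lambda s^{n-1}.
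\end{equation}
After rescaling, $\int u_n^2dx_n$ is bounded in $BV$, by \eqref{dP}. The Sobolev inequality and \eqref{tilt} then show that the part of $\mathcal C$ over $B'_{2s}\setminus\Omega$ has $\mu$-measure at most $C\lambda^\eps s^{n-1}$.

\emph{Step 3. The forces.} Let $J_i$ be the integral of $u_n\nabla'u$ on the $i$-th core, and let $a(q):=q/\sqrt{1+|q|^2}$. By Lemma \ref{Lcore}, $J_i=-\sigma_ia(\nabla y_i)+O(\ell^{-1/4})$. Use $u$ as the variable of integration, and note that $\partial_nP=u_n\Delta'u-\nabla'u\cdot\nabla'u_n$. This shows that $\Div J_i$ is the increment of $P$ across the core.

Let $\mathcal R:=\sqrt{\gt\gG}+\sum_c\gG^{m/(2m-2)}+s^{-2}$, where the sum is over the wells. Since $1/2<m/(2m-2)\le1$, \eqref{gt} gives $\int_\Omega\mathcal R\le C\lambda^\eps s^{n-2}$. By \eqref{dP} we have $|P|\le Cs^{-2}+C\sqrt{(1+\gt)\gG}$ on the whole segment. Moreover, $P$ oscillates by at most $C\mathcal R$ on each gap, and $|P|\le C\mathcal R$ below the first core and above the last.

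If $\gt$ is not small, then $|P|\le C\mathcal R$ everywhere on the segment. If $\gt$ is small, then $u$ stays near one well $c$ on each gap. On an attractive gap, $|P|\le C\mathcal R$ by Lemma \ref{Lkink}. A repulsive gap contains a point where $u=c$, and there $P\le0$. If this value of $P$ is less than $-C\mathcal R$, with $C$ large, we call it $F_i$; then $|P|\ge|F_i|/2$ on the gap. In all other cases, and for $i=0,Q$, we set $F_i:=0$. Thus
\begin{equation}\label{force}
\begin{gathered}
\Div J_i=F_i-F_{i-1}+O(\mathcal R),\qquad -C(\sqrt\gG+s^{-2})\le F_i\le0,\\
|F_i|(y_{i+1}-y_i)\le C\gt+C\ell^{1/4}|F_i|.
\end{gathered}
\end{equation}

\emph{Step 4. Comparison with minimal graphs.} Rescale to $s=1$, so that $F_i$ becomes $sF_i$, which is bounded in $L^2$. Extend $F_i$ by zero outside $\Omega$. The functions $y_i\chi_\Omega$ and $\chi_\Omega\nabla y_i$ are bounded in $BV$. The singular parts of their derivatives have mass at most $C\sqrt\lambda$.

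Mollify $y_i\chi_\Omega$ at a scale that is a small power of $\lambda$. We obtain ordered functions $\hat y_i$ on $B'_{3/2}$ with $|\nabla\hat y_i|\le1/2$ and
\[
\|\hat y_i-y_i\chi_\Omega\|_{L^2}+\|\nabla\hat y_i-\chi_\Omega\nabla y_i\|_{L^2}\le C\lambda^\eps.
\]
By \eqref{force}, for every bounded $\varphi\in H^1_0(B'_{3/2})$,
\[
\Big|\sigma_i\int a(\nabla\hat y_i)\cdot\nabla\varphi-\int(F_i-F_{i-1})\varphi\Big|\le C\lambda^\eps\big(\|\nabla\varphi\|_{L^2}+\|\varphi\|_{L^\infty}\big).
\]
Modify $a$ for $|q|>1$ so that it is the gradient of a smooth uniformly convex function with bounded Hessian. Let $z_i$ solve $\Div a(\nabla z_i)=0$ in $B'_{3/2}$ with boundary values $\hat y_i$. The $z_i$ are ordered, and bounded in $C^2(B_1')$. Take $\varphi_i:=\hat y_i-z_i$ and sum over $i$. Since $F_i\le0$ and $z_i\le z_{i+1}$,
\begin{align*}
\frac1C\sum_i\int|\nabla\varphi_i|^2&\le\sum_i\int|F_i|(\varphi_{i+1}-\varphi_i)+C\lambda^\eps\\
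&\le\sum_i\int|F_i|(\hat y_{i+1}-\hat y_i)+C\lambda^\eps\le C\lambda^\eps.
\end{align*}
The graphs $z_i$ that meet $B_{Ct}$ are ordered and have bounded curvature. So their slopes in $B'_t$ agree up to $C\sqrt t$. Together with Step 2, this gives $E(0,ts)\le Ct+Ct^{-n-1}\lambda^\eps$. We take $t=\lambda^\varkappa$.
\end{proof}

\begin{corollary}\label{Cdec}
After a rotation, there is $\eps_o>0$ such that, for $x\in\T$ and $r\ge1$,
\[
\int_{B_r(x)}|\nabla'u|^2\le Cr^{n-1-2\eps_o},\qquad\int_{B_r(x)}\A^2\le Cr^{n-3-\eps_o}.
\]
\end{corollary}

\begin{proof}
Take $\lambda_0$ small and then $r_0$ large. Set $\lambda_{j+1}:=\lambda_j^{1+\varkappa}$ and $r_{j+1}:=r_j/\lambda_j$. Then $\lambda_j\ge r_j^{-\varkappa}$. By Corollary \ref{Cflat}, Proposition \ref{Pone} and induction, $\omega(r_{j+1})\le C\lambda_j^\varkappa$. As $r_{j+2}\le r_0\lambda_j^{-C}$, we get $\omega(r)\le Cr^{-\eps}$. So the optimal directions for $B_r(x)$ converge at a polynomial rate, up to sign, and their limit does not depend on $x$. This proves the first estimate. The second follows from \eqref{EN}.
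\end{proof}

\section{Rigidity and symmetry from the limit interface}\label{S4}

We take $0\in\T$. All the hyperplanes in Corollary \ref{Cflat} are now horizontal. Enlarging $L_o$, we have $|\nu'|\le1/4$ at $L_o$-good points. The limits centered at the origin are cones, so $|x_n|=o(|x'|)$ as $x\to\infty$ in $\T$.

\subsection{The sheets and their equations}

For each large dyadic $s$, take $\ell:=s^{\eps_o/200}$ and remove from $\R^{n-1}$ the shadow of the irregular points with $s/4\le|x'|\le4s$. Remove also a large closed ball, and call $\Omega$ the remaining open set. By Corollary \ref{Cdec},
\begin{equation}\label{Om}
|B'_s\setminus\Omega|+\HH^{n-2}(B_s'\cap\partial\Omega)\le Cs^{n-3-\eps_o/2}.
\end{equation}
When we deal with a point $x'\in\Omega$, $s$ is the dyadic number with $s\le|x'|<2s$. By Lemma \ref{Lcore}(ii) and Corollary \ref{Cdec}, $|\nu'|\le C\ell^{-\eps_o}$ at the points over $x'$ where $W(u)>\ell^{-1/2}$. So all these points belong to cores. We put $b(x'):=\int_{|x_n|\le|x'|}\A^2dx_n$.

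\begin{lemma}\label{Lpat}
All vertical lines over $\Omega$ have the same pattern, of length $Q\ge1$. Let $y_1<\dots<y_Q$ be the heights of the crossings, and let $\varkappa>0$. If $x'\in\Omega$ is far enough, $z\in\T$ and $|z'-x'|\le s/4$, then
\[
\min_i|z_n-y_i(x')|\le\varkappa|z'-x'|+C.
\]
\end{lemma}

\begin{proof}
By Corollary \ref{Cflat}, in a ball of radius $r\ge C_\theta$ the set $\T$ lies in $C$ horizontal slabs of thickness $\theta r$, with $C$ independent of $\theta$. We iterate this with $\theta$ small. For $\ell\le t\le s$, the part of $\T$ over $B'_t(x')$ is then covered by $C\sqrt\ell$ balls of radius $t$. By \eqref{bad}, it contains at most $Ct^{n-5/2}$ separated $L_o$-bad points.

Let $J$ be an interval such that $B'_t(x')\times\partial J$ does not meet $\T$. The pattern of the crossings in $J$ is locally constant away from the projections of the bad points. By \eqref{iso}, one pattern occupies a fraction $1-o(1)$ of $B'_{t'}(x')$, for each $t'\in[\ell,t]$. This pattern is the same for comparable values of $t'$, hence for all of them. For $t'=\ell$ it is the pattern of the line over $x'$.

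With $J=\R$ and $t=s$, we see that points of $\Omega$ at distance at most $s/4$ have the same pattern. By \eqref{Om}, all the points of $\Omega$ do.

The last assertion follows from Lemma \ref{Lcore}(ii) if $|z'-x'|\le\ell/4$. Otherwise, take $t=4|z'-x'|$ and an admissible interval $J\ni z_n$ of length between $\varkappa t/C$ and $\varkappa t/4$, with ends at distance at least $\varkappa t/C$ from $\T$. By Proposition \ref{Pvar} and Corollary \ref{Cflat}, such a $J$ exists and its prevailing pattern is not empty. This also shows that $Q\ge1$.
\end{proof}

We relabel the constants $\sigma_k$ as before, and set $\Theta:=\sum_{i=1}^Q\sigma_i$. By \eqref{Om}, the limit of $\Sigma$ centered at the origin has multiplicity $Q$, and the limit of $\mu$ has density $\Theta$.

The next estimate controls the slowly decaying tails.

\begin{lemma}\label{LHardy}
There is $d_o$ such that, for large $r$,
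\[
\int_{B_r}d^{-1-\beta_o/2}|\nabla'u|\le C\int_{B_{2r}\cap\{d\le d_o\}}|\nabla'u|+Cr^{n-2}.
\]
\end{lemma}

\begin{proof}
Let $\vartheta:=1-\beta_o/2$ and
\[
U(x):=\int(1+|x-z|^2)^{-(n-1+\beta_o)/2}d\mu(z),\qquad\zeta:=U^{-\vartheta/\beta_o}.
\]
By the density estimates and \eqref{decay}, $|D^k\zeta|\le Cd^{\vartheta-k}$ for $k\le2$. Rescale around points at which $d\to\infty$. At these points, $U$ and its first two derivatives converge to those of a function $U_\infty=\sum c_i|x_n-a_i|^{-\beta_o}$ with $c_i>0$. The Cauchy--Schwarz inequality gives $U_\infty U_\infty''\ge(1+1/\beta_o)(U_\infty')^2$. As $\vartheta<1$, it follows that $\Delta\zeta\le-d^{\vartheta-2}/C$ where $d\ge d_o$.

Test $\Delta|\nabla'u|\ge W''(u)|\nabla'u|$ with $\zeta$ times a cutoff for $B_r$ in $B_{2r}$. By \eqref{decay}, the derivatives of the cutoff contribute at most $Cr^{n-2}$. It remains to bound the integral of $|u-c|^{m-2}d\,w$ on $\mathcal O_c\cap B_{2r}$.

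If $\beta>1/2$, the integrand is at most $Cw/d$. By \eqref{over} and \eqref{decay}, the integral is at most $Cr^{(n-3)/2}r^{(n-1)/2}$. If $\beta\le1/2$, the integrand is at most $Cd^\beta|u-c|^{m/2}w$. By \eqref{over}, the integral is at most $Cr^{\beta+n-p}$. Both bounds are $O(r^{n-2})$.
\end{proof}

Set $h_i:=y_{i+1}-y_i$ and $\bar y_i:=(y_i+y_{i+1})/2$ for $0<i<Q$, and $\bar y_0:=-|x'|$, $\bar y_Q:=|x'|$. Note that $h_i\to\infty$ and $h_i=o(|x'|)$ as $x'\to\infty$ in $\Omega$. In this section we define
\[
J_i:=\int_{\bar y_{i-1}}^{\bar y_i}u_n\nabla'u\,dx_n,\qquad F_i:=\big(P+|\nabla'u|^2+u_n\nabla'u\cdot\nabla\bar y_i\big)(x',\bar y_i).
\]
By \eqref{stress}, $\Div J_i=F_i-F_{i-1}$ in $\Omega$, and $|F_0|+|F_Q|\le C|x'|^{-2-2\beta_o}$. We extend $y_i$, $h_i$, $F_i$ and $J_i$ by zero outside $\Omega$.

\begin{lemma}\label{Leq}
Let $0\le a<1$ and suppose that, for $r\ge1$,
\begin{equation}\label{Ha}
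\sum_i\int_{B'_r\cap\Omega}|\nabla y_i|\le Cr^{n-2+a}.
\end{equation}
Then $\sigma_i\Delta y_i=F_{i-1}-F_i+S_i+\Div\mathcal E_i$ in $\R^{n-1}$, where $S_i$ and $\mathcal E_i$ are measures with
\[
|S_i|(B'_r)\le Cr^{n-3-\eps},\qquad|\mathcal E_i|(B_r')\le Cr^{n-2+a-\eps},
\]
and $\eps$ does not depend on $a$.
\end{lemma}

\begin{proof}
Take $\mathcal E_i:=\sigma_iDy_i+J_i$. The measure $S_i$ and the singular part of $Dy_i$ are carried by $\partial\Omega$, and \eqref{Om} bounds them. By Lemma \ref{Lcore}, in $\Omega$,
\[
|\sigma_i\nabla y_i+J_i|\le C\ell^{-\eps}|\nabla y_i|+C\ell\sqrt b+C\ell^{-\eps}\int_{|x_n|\le|x'|}d^{-1-\beta_o/2}|\nabla'u|\,dx_n.
\]
By Corollary \ref{Cdec}, $\int_{B'_r}\ell\sqrt b\le Cr^{n-2-\eps}$. For the last term we use Lemma \ref{LHardy}. Over $\Omega$, the set $\{d\le d_o\}$ lies in the cores, and on the $j$-th core $\int|\nabla'u|\,dx_n\le C|\nabla y_j|+C\ell\sqrt b$. The part of $B_{Cr}$ over the complement of $\Omega$ has volume $O(r^{n-2})$.
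\end{proof}

\subsection{The interaction between two sheets}

Let $\gamma_i$ be the exponent $\gamma$ of the well $c$ of the $i$-th gap. We write $\kappa_i:=k_ih_i^{-p}$ if $m>2$, and $\kappa_i:=k_ie^{-\lambda_ch_i}$ if $m=2$, with constants $k_i>0$ determined below. We denote by $\kappa_i'$ the derivative with respect to $h_i$. Both functions are extended by zero outside $\Omega$.

\begin{lemma}\label{Lgap}
There are sets $\Omega_i\subseteq\Omega$ such that
\begin{equation}\label{atyp}
\begin{gathered}
\int_{B'_r\setminus\Omega_i}|\kappa_i'|\le Cr^{n-3-\eps},\\
\int_{B'_r\setminus\Omega_i}(\kappa_i+|F_i|)\le Cr^{n-3+\gamma_i-\eps},
\end{gathered}
\end{equation}
and such that $F_i=\pm(1+o(1))\kappa_i$ as $x'\to\infty$ in $\Omega_i$. The sign is $+$ for attractive gaps and $-$ for repulsive ones. Moreover, for every $\eta\in C_c^\infty(\R^{n-1}\setminus\{0\})$,
\begin{equation}\label{stab}
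\limsup_{r\to\infty}\ 4r^{3-n}\sum_{i\ \mathrm{attractive}}\int|\kappa_i'|\,\eta^2(x'/r)\,dx'\le\Theta\int|\nabla\eta|^2.
\end{equation}
\end{lemma}

\begin{proof}
Write $h=h_i$ and $z=(x',\bar y_i)$.

\emph{Step 1. Degenerate wells.} Let $b^*(x')$ be the sum of $b(x')$ and of the means of $b$ on the balls $B'_{2^j}(x')$, $1\le2^j\le s/2$. Define $\Omega_i$ by $b^*\le s^{-\eps_o/2}h^{-p-1}$. By Lemmas \ref{Lpat} and \ref{Llow}, $|F_i|\le Ch^{-p}$. So \eqref{atyp} follows from Corollary \ref{Cdec} and H\"older's inequality.

Let $x'\to\infty$ in $\Omega_i$. By the same two lemmas, a subsequence of $h^\beta(u(z+h\,\cdot)-c)$ converges in $C^2_{loc}(\{|x_n|<1/2\})$. The limit $V$ is a stable solution of the homogeneous equation determined by \eqref{H}. It has $\A=0$ near the origin, so it is 1D. By Lemma \ref{Lline}, $V=V(y)$ with $y=x_n$, and $V$ blows up at $y=\pm1/2$ on the sides of the well prescribed by the two layers. Its pressure $P_V$ is constant.

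In the repulsive case $V$ changes sign, and so $P_V<0$. In the attractive case, let us say that $V\to+\infty$ at both ends. Then $V$ is even, and $\Phi:=\beta V+yV'$ is an even solution of the linearized equation that is positive near the ends. If $V(0)<0$, then $\Phi$ would have two zeros, against stability. Hence $V>0$, $\Phi>0$ and $P_V>0$.

In both cases, scaling shows that $P_V$ is determined by the width of the slab. We set $k_i:=|P_V|$, and the formula for $F_i$ follows. In the attractive case we record that
\begin{equation}\label{Wr1}
V''\Phi-V'\Phi'=pP_V,\qquad V'/\Phi\to2\ \text{ as }y\to1/2.
\end{equation}

\emph{Step 2. Nondegenerate wells.} Write $\lambda=\lambda_c$ and define $\Omega_i$ by $\lambda h\le4\log s$. Outside $\Omega_i$ we have $\kappa_i+|F_i|\le Cs^{-3}$, which gives \eqref{atyp}.

Let $x'\in\Omega_i$, and let $t$ be the distance of $x_n$ from $\{y_i(x'),y_{i+1}(x')\}$. Over $B'_{\log^2s}(x')$ the sheets are horizontal up to $o(1)$. Between them, $|u-c|\le C_\varkappa e^{-(\lambda-\varkappa)t}$. Where $t\ge C_\varkappa$ we have $\Delta|\nabla'u|\ge(\lambda-\varkappa)^2|\nabla'u|$, and $|\nabla'u|\le s^{-\eps}$ where $t=C_\varkappa$. A barrier, with $\varkappa$ small, and interior estimates give
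\[
|\nabla'u|+|\Delta'u|\le Cs^{-\eps}e^{-\lambda t}
\]
over the ball of half the radius. So, over $x'$, the function $v:=u-c$ satisfies
\[
v_{nn}=\lambda^2v+O\big(e^{-(1+\alpha/2)\lambda t}+s^{-\eps}e^{-\lambda t}\big).
\]
Integrate the derivative of $e^{\lambda t}(v\pm v_n/\lambda)$ from the midpoint toward the upper and the lower sheet, respectively. Near the sheets, $u$ converges to the two layers. We obtain
\[
e^{\lambda h/2}(u(z+\cdot)-c)\to V(y):=k_+e^{\lambda y}+k_-e^{-\lambda y},
\]
where $k_\pm\ne0$ are the coefficients of the tails of these layers. Thus $P_V=2\lambda^2k_+k_-$, and again we set $k_i:=|P_V|$. In the repulsive case $k_+k_-<0$. In the attractive case $k_+=k_-$, say positive, and $\Phi:=V$ satisfies
\begin{equation}\label{Wr2}
V''\Phi-V'\Phi'=2P_V,\qquad V'/\Phi\to\lambda\ \text{ as }y\to\infty.
\end{equation}

\emph{Step 3. Stability.} Let $\Pi$ be a bounded open set and let $\zeta-w\in H^1_0(\Pi)$. The equation of $\phi$ gives
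\begin{align*}
&\int_\Pi\big(|\nabla w|^2+W''(u)w^2\big)-\big(|\nabla\zeta|^2+W''(u)\zeta^2\big)\\
&\qquad=\int_\Pi|Z|^2-|\nabla\zeta-\zeta\nabla\log\phi|^2\le\int_\Pi|Z|^2.
\end{align*}
For an attractive gap, we use this in the rescaled variables, with $\Pi:=B'_K\times(-Y,Y)$ and
\[
\zeta:=w+\xi(x')\Big(\frac{V'(Y)}{\Phi(Y)}\,\Phi-|V'|\Big).
\]
Here $\xi$ is a cutoff for $B'_{K-1}$ in $B_K'$. The left side converges to
\[
2\,\frac{V'(Y)}{\Phi(Y)}\,(V''\Phi-V'\Phi')\int(2\xi-\xi^2)-C_Y\int|\nabla\xi|^2 .
\]
Given $\varkappa>0$, we choose $Y$ according to \eqref{Wr1} or \eqref{Wr2}, and then $K$ large. In the original variables we obtain a cylinder $\Pi_i(x')$ around $z$, with radius $\varrho=Kh$ or $\varrho=K$, such that
\[
\int_{\Pi_i(x')}|Z|^2\ge(4-\varkappa)\,|\kappa_i'|\,|B'_\varrho|\qquad\text{for all far }x'\in\Omega_i.
\]
Multiply by $\eta^2(x'/r)/|B'_\varrho|$, integrate in $x'$ and sum over $i$. For fixed $x'$ the cylinders are disjoint. Those containing a given point have the same radius up to a factor $1+o(1)$, because $P=(1+o(1))\kappa_i$ in $\Pi_i(x')$. Let $\mathcal U$ be the union of the cylinders. By Fubini's theorem, \eqref{SZ} and \eqref{atyp},
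\[
(4-\varkappa)\sum_i\int|\kappa_i'|\eta^2(x'/r)\le\int_{\mathcal U}|Z|^2\eta^2(x'/r)+o(r^{n-3}).
\]
As $d\to\infty$ at infinity in $\mathcal U$, we have $\mu(\mathcal U\cap B_r)=o(r^{n-1})$. So \eqref{stab} follows from the identity in \eqref{SZ}, applied to $\eta(x'/r)$ times a cutoff in $x_n/r$.
\end{proof}

\begin{proposition}\label{PQ}
We have $Q=1$.
\end{proposition}

\begin{proof}
Suppose that $Q\ge2$ and let $\gamma:=\max\gamma_i$. By \eqref{stab} and H\"older's inequality, for attractive gaps,
\begin{equation}\label{att}
\int_{B'_r}|\kappa_i'|\le Cr^{n-3},\qquad\int_{B_r'}(\kappa_i+|F_i|)\le Cr^{n-3+\gamma_i}.
\end{equation}
Let $\langle g\rangle_r$ be the mean of $g$ for the centered Gaussian measure on $\R^{n-1}$ with covariance $r^2I$. Then $\frac d{dr}\langle g\rangle_r=r\langle\Delta g\rangle_r$.

\emph{Step 1. Estimate \eqref{Ha} holds with $a=\gamma$.} By Corollary \ref{Cdec} it holds for some $a\in[\gamma,1)$. Consider
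\[
K_i:=\sum_{j\le i<l}\sigma_j\sigma_l(y_l-y_j)\ge\frac1C\sum_jh_j.
\]
By Lemma \ref{Leq}, $\Delta K_i=\Theta F_i$ up to errors of the kind given there. Hence
\begin{equation}\label{K}
\langle K_i\rangle_r=\Theta\int_1^rt\langle F_i\rangle_t\,dt+O(1+r^{a-\eps}).
\end{equation}
For a repulsive gap, \eqref{K} and Lemma \ref{Lgap} give
\begin{equation}\label{rep}
\langle K_i\rangle_r+r^{3-n}\int_{B_r'}(\kappa_i+|F_i|)\le C(1+r^{a-\eps}).
\end{equation}
Let $a':=\max\{a-\eps/2,\gamma\}$. The measures $F_{i-1}-F_i+S_i$ then have mass at most $Cr^{n-3+a'}$ in $B'_r$.

Mollify the equation of $y_i$ at scale $1$. The gradient of the mollified $y_i$ is the gradient of the Newtonian potential of the right side, since the difference is harmonic and its means on large balls tend to zero. The kernels that act on the measures just described and on $\mathcal E_i$ are bounded by $C|x'|^{2-n}$ and $C(1+|x'|)^{1-n}$, respectively. So the $L^1(B_r')$ norm of this gradient is at most
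\[
Cr^{n-2+a'}+Cr^{n-2+a-\eps}\log r\le Cr^{n-2+a'}.
\]
By \eqref{ptw}, Corollary \ref{Cdec} and \eqref{Om}, this gradient differs from $\chi_\Omega\nabla y_i$ by $O(r^{n-2-\eps})$ in $L^1(B'_r)$. Thus \eqref{Ha} holds with $a'$, and finitely many steps lead to $a=\gamma$.

\emph{Step 2. All gaps are attractive and have $\gamma_i=\gamma$.} Otherwise, \eqref{att}, \eqref{K} and \eqref{rep} give $\langle h_j\rangle_r\le C(1+r^{\gamma-\eps})$ for all $j$. If $\gamma=0$, this contradicts $h_j\to\infty$. If $\gamma>0$, take $j$ with $\gamma_j=\gamma$. By \eqref{att} or \eqref{rep}, the mean of $h_j^{-p}$ on $B'_r\cap\Omega$ is at most $Cr^{\gamma-2}=Cr^{-p\gamma}$. So $\langle h_j\rangle_r\ge r^\gamma/C$, again a contradiction.

It follows that all sheets have the same type, with constant $\sigma$. Up to the errors in Lemmas \ref{Leq} and \ref{Lgap},
\begin{equation}\label{h}
\sigma\Delta h_i=2F_i-F_{i-1}-F_{i+1}\le(2+o(1))\,\kappa_i.
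\end{equation}

\emph{Step 3. Comparison with Hardy's constant.} Recall that $n-1=7$, and set
\[
[g]:=\frac1{|S^6|\log R}\int_{B'_R\cap\Omega}g\,|x'|^{-7}dx',\qquad X_i:=\big[\,|x'|^2|\kappa_i'|\,\big].
\]
Use \eqref{stab} with $\eta=|x'|^{-5/2}\xi(\log|x'|)$, where $\int(\xi')^2/\int\xi^2$ is small, and average in $\log r\in(0,\log R)$. As $R\to\infty$,
\begin{equation}\label{X1}
4\sum_{i=1}^{Q-1}X_i\le\frac{25}4\,Q\sigma+o(1).
\end{equation}
We claim that, on the other hand,
\begin{equation}\label{X2}
X_i\ge\frac\sigma2(2-\gamma)(5+\gamma)-o(1).
\end{equation}

Suppose first that $\gamma>0$, and put $g:=h_i|x'|^{-\gamma}$. By \eqref{att} and \eqref{K}, $\langle h_i\rangle_r$ is comparable to $r^\gamma$. Test \eqref{h} with $|x'|^{-5-\gamma}$, cut off at the radii $1$ and $R$. The cutoffs and the errors contribute $o(\log R)$, so
\[
\sigma\gamma(5+\gamma)[g]\le2k_i[g^{-p}]+o(1).
\]
Now $[1]\to1$, and $g$ and $g^{-p-1}$ are oppositely ordered. Chebyshev's inequality gives $[g^{-p}]\le(1+o(1))[g][g^{-p-1}]$. Also $X_i=pk_i[g^{-p-1}]$ is bounded, so that $[g]\ge1/C$. Since $p\gamma=2-\gamma$, we get \eqref{X2}.

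Suppose now that $\gamma=0$. By Jensen's inequality and \eqref{att}, $\lambda_c\langle h_i\rangle_R\ge(2-o(1))\log R$. The integral in $r\,dr$ of the Gaussian densities is the Newtonian kernel $|x'|^{-5}/(5|S^6|)$. So \eqref{h} gives
\[
\sigma\lambda_c\langle h_i\rangle_R\le\Big(\frac25X_i+o(1)\Big)\log R,
\]
and \eqref{X2} follows again.

As $Q\le2(Q-1)$, \eqref{X1} and \eqref{X2} imply $(2-\gamma)(5+\gamma)\le25/4$. But the left side exceeds $68/9$ for $0\le\gamma<2/3$.
\end{proof}

\subsection{Proof of the symmetry result}

It remains to treat a single sheet. We do not yet know that $u$ takes its values between the two wells.

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1. The set $\T$ is close to a graph.} Let $x\in\T$. By Proposition \ref{PQ}, the area ratio of $\Sigma$ in $B_r(x)$ tends to $1$ as $r\to\infty$. Suppose that this ratio is at most $1+\varkappa$ in $B_{2r}(x)$, with $\varkappa$ small and $r\ge C$. By Corollary \ref{Cflat}, the same holds in $B_r(x)$, and $\T\cap B_r(x)$ is within $r/100$ of the horizontal hyperplane through $x$. By downward induction, this is true for all $r\ge C$.

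We may assume that $u$ increases across the sheet, which has type $k$. Let $\Psi$ be smooth and nondecreasing, with $\Psi=0$ below $t_k-\delta$ and $\Psi=1$ above $t_k+\delta$. Define
\[
Y(x'):=\int_\R\big(\chi_{(0,\infty)}(x_n)-\Psi(u)\big)dx_n,\qquad N:=\frac{(-\nabla Y,1)}{\sqrt{1+|\nabla Y|^2}}.
\]
Then $d$ is comparable to $1+|x_n-Y(x')|$, and $|D^2Y|\le C$. On a line that crosses $\Sigma$ at an $L$-good point, with $L$ large, $Y$ is an average of the heights of level sets.

Let $\B(R):=\int_{B_R}\A^2$. The other lines are handled by \eqref{bad}, since $\int w^2dx_n\le C$. Using also \eqref{ptw}, we obtain for large $R$
\begin{equation}\label{Y1}
\begin{gathered}
\int_{B_R'}|D^2Y|^2\le C\B(3R),\\
\int_{B_R\cap\{d\le L\}}|\nu-N|^2d\mu\le C_L\B(3R).
\end{gathered}
\end{equation}
On a side of the graph of $Y$ where the well is degenerate, Lemma \ref{Lline} gives
\begin{equation}\label{Y2}
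\int_{B_R\cap\{d\le T\}}|\nu-N|^2d\mu\le CT^2\B(CR)\qquad\text{for all }T\ge1.
\end{equation}

\emph{Step 2. A blow-down.} If $\B\equiv0$, then $u$ is 1D. Suppose that $\B\not\equiv0$. By Corollary \ref{Cdec}, $r^{3-n}\B(r)\to0$. So there is a sequence $r\to\infty$ along which
\[
\B(tr)\le t^{n-3}\B(r)\ \text{ for all }t\ge1,\qquad\tau^2:=r^{3-n}\B(r)\to0.
\]
Let $\bar q$ be the mean of $\nabla Y$ on $B'_r$, which tends to $0$, and let $e$ be the unit vector in the direction of $(-\bar q,1)$. By \eqref{Y1}, the functions $\tau^{-1}(\nabla Y(r\,\cdot)-\bar q)$ have squared $L^2(B_t')$ norms at most $Ct^n$. A subsequence converges in $L^2_{loc}$ to a gradient field $q$. It has zero mean on $B'_1$, and $\int_{B'_t}|\nabla q|^2\le Ct^{n-3}$ for $t\ge1$. We will prove that
\begin{equation}\label{goal}
\int_{B_{2r}}|\nu-e|^2d\mu=o(\tau^2r^{n-1}).
\end{equation}
By \eqref{Cac}, this gives the contradiction $\B(r)=o(\B(r))$.

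Let $v$ be the distance of $\nabla u$ from the ray $\R_+e$. Then $v\le w|\nu-e|\le2v$ and, by convexity, $\Delta v\ge W''(u)v$. On a side where the well is nondegenerate, test this inequality with $ve^{-2|x|/r}$ times a cutoff in $d$. We get
\begin{equation}\label{Y3}
\int v^2e^{-2|x|/r}\le C\int_{\{d\le C\}}v^2e^{-2|x|/r}.
\end{equation}
By \eqref{Y1}, \eqref{Y2} and \eqref{Y3},
\begin{equation}\label{Y4}
\int_{B_{tr}}|\nu-e|^2d\mu\le C_t\tau^2r^{n-1}.
\end{equation}

\emph{Step 3. We have $q=0$.} Let $\xi\in C_c^\infty(\R^{n-1})$ have zero integral. In coordinates in which $e$ is vertical, test \eqref{stress} with $\xi(x'/r)\chi(x_n/r)e$, where $\chi$ is a cutoff equal to $1$ near $0$. This gives
\[
\int\chi\,u_e\nabla u\cdot\nabla\xi=\int(P+w^2-u_e^2)\,\xi\,\partial_e\chi.
\]
On each of the two boxes where $\xi\partial_e\chi\ne0$ we may subtract from $P$ its mean. There $d\ge r/C$. So, by Poincar\'e's inequality, \eqref{dP}, \eqref{decay} and \eqref{Y4}, the right side is $o(\tau r^{n-2})$.

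By \eqref{Y4}, the left side is $\int\chi\,(\nu-e)\cdot\nabla\xi\,d\mu+o(\tau r^{n-2})$, and the set $\{d\ge L\}$ contributes at most $CL^{-1/2}\tau r^{n-2}$. On $\{d\le L\}$ we may replace $\nu$ with $N$, by \eqref{Y1}. Moreover, $\int w^2dx_n$ is bounded and, after rescaling, converges in measure to $\sigma_k$. Letting $r\to\infty$ and then $L\to\infty$, we find $\int q\cdot\nabla\xi=0$.

So $q$ is a gradient with constant divergence, and it is harmonic. By its growth it is constant, hence zero. Therefore the set $\{d\le L\}$ and, by \eqref{Y3}, a nondegenerate side contribute $o(\tau^2r^{n-1})$ to the left side of \eqref{goal}.

\emph{Step 4. A degenerate side.} Suppose that the upper well $c$, say, is degenerate. By \eqref{Y2} and Step 3, the functions $\hat v:=\tau^{-1}r^{1/2}v(r\,\cdot)$ satisfy, on this side,
\begin{equation}\label{Y5}
\limsup_{r\to\infty}\int_{B_t\cap\{x_n<\theta\}}\hat v^2\le C\theta^2t^{n-3}\qquad(\theta>0,\ t\ge1).
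\end{equation}
It thus suffices to show that $\hat v\to0$ in $L^2_{loc}(\{x_n>0\})$. If $r^{p+2-n}\B(r)\to\infty$, this follows from $w^2\le Cd^{-p}$. So we assume that $\B(r)\le Cr^{n-2-p}$.

We claim that $r^2W''(u(r\,\cdot))\ge-o(1)$ locally uniformly in $\{x_n>0\}$. This is clear unless $W<0$ just above $c$. In that case, let $V$ be the limit of $r^\beta(u(r\,\cdot)-c)^+$ in $\{x_n>0\}$, extended by zero below. Cut off $(u-c)^+$ between the levels $\delta$ and $2\delta$, and use \eqref{bad} and \eqref{over}. This shows that $V\in H^1_{loc}(\R^n)\cap L^m_{loc}(\R^n)$.

Where $V>0$, it is a stable solution of $-\Delta V=a_oV^{m-1}$ with $a_o>0$. Following \cite{Far}, take $\vartheta:=2m-3$, so that $\vartheta^2<(m-1)(2\vartheta-1)$, and let $V_K:=\min\{V,K\}$. Test the equation with $VV_K^{2\vartheta-2}\eta^2$ and stability with $VV_K^{\vartheta-1}\eta$. As in Lemma \ref{Ltail}, and by Young's inequality, we obtain
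\[
\int_{B_t}V^mV_K^{2\vartheta-2}\le Ct^{\,n-2-4\vartheta/(m-2)}\le Ct^{n-10}.
\]
Hence $V=0$, and the claim follows.

Since $\Delta v\ge W''(u)v$, a subsequence of $\hat v$ converges in $L^2_{loc}(\{x_n>0\})$ to a nonnegative subharmonic function. By \eqref{Y5} and Caccioppoli's inequality, this function is in $H^1$ up to the boundary, locally, and has zero trace. So its extension by zero is subharmonic in $\R^n$. By \eqref{Y5} with $\theta=t$, the integral of its square on $B_t$ is at most $Ct^{n-1}$. It therefore vanishes, by the mean value inequality.

This proves \eqref{goal} and completes the proof.
\end{proof}

\begin{thebibliography}{CFFFS26}

\bibitem[AAC01]{AAC} G.~Alberti, L.~Ambrosio and X.~Cabr\'e, \emph{On a long-standing conjecture of E.~De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property}, Acta Appl. Math. \textbf{65} (2001), 9--33.

\bibitem[All72]{All} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

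\bibitem[AC00]{AC} L.~Ambrosio and X.~Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. \textbf{13} (2000), 725--739.

\bibitem[BCN97]{BCN} H.~Berestycki, L.~Caffarelli and L.~Nirenberg, \emph{Further qualitative properties for elliptic equations in unbounded domains}, Ann. Scuola Norm. Sup. Pisa \textbf{25} (1997), 69--94.

\bibitem[CFRS20]{CFRS} X.~Cabr\'e, A.~Figalli, X.~Ros-Oton and J.~Serra, \emph{Stable solutions to semilinear elliptic equations are smooth up to dimension 9}, Acta Math. \textbf{224} (2020), 187--252.

\bibitem[CFFFS26]{CFFFS} H.~Chan, X.~Fern\'andez-Real, A.~Figalli, E.~Florit-Simon and J.~Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem[DG79]{DG} E.~De Giorgi, \emph{Convergence problems for functionals and operators}, Recent Methods in Nonlinear Analysis (Rome, 1978), Pitagora, 1979, 131--188.

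\bibitem[dPKW11]{dPKW} M.~del Pino, M.~Kowalczyk and J.~Wei, \emph{On De Giorgi's conjecture in dimension $N\ge9$}, Ann. of Math. \textbf{174} (2011), 1485--1569.

\bibitem[DFV18]{DFV} S.~Dipierro, A.~Farina and E.~Valdinoci, \emph{Density estimates for degenerate double-well potentials}, SIAM J. Math. Anal. \textbf{50} (2018), 6333--6347.

\bibitem[DF22]{DF} L.~Dupaigne and A.~Farina, \emph{Classification and Liouville-type theorems for semilinear elliptic equations in unbounded domains}, Anal. PDE \textbf{15} (2022), 551--566.

\bibitem[Far07]{Far} A.~Farina, \emph{On the classification of solutions of the Lane--Emden equation on unbounded domains of $\R^N$}, J. Math. Pures Appl. \textbf{87} (2007), 537--561.

\bibitem[FV14]{FV} A.~Farina and E.~Valdinoci, \emph{1D symmetry for semilinear PDEs from the limit interface of the solution}, arXiv:1410.3206.

\bibitem[FS25]{FS} E.~Florit-Simon and J.~Serra, \emph{On stable solutions to the Allen--Cahn equation with bounded energy density in $\R^4$}, arXiv:2509.02739.

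\bibitem[GG98]{GG} N.~Ghoussoub and C.~Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. \textbf{311} (1998), 481--491.

\bibitem[Hut86]{Hut} J.~E. Hutchinson, \emph{Second fundamental form for varifolds and the existence of surfaces minimising curvature}, Indiana Univ. Math. J. \textbf{35} (1986), 45--71.

\bibitem[HT00]{HT} J.~E. Hutchinson and Y.~Tonegawa, \emph{Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory}, Calc. Var. Partial Differential Equations \textbf{10} (2000), 49--84.

\bibitem[L+26a]{L1} Y.~Liu, T.~Luo, K.~Wang, J.~Wei, Y.~Wei and K.~Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem[L+26b]{L2} Y.~Liu, T.~Luo, K.~Wang, J.~Wei, Y.~Wei and K.~Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.

\bibitem[LWW17]{LWW} Y.~Liu, K.~Wang and J.~Wei, \emph{Global minimizers of the Allen--Cahn equation in dimension $n\ge8$}, J. Math. Pures Appl. \textbf{108} (2017), 818--840.

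\bibitem[LWWW24]{LWWW} Y.~Liu, K.~Wang, J.~Wei and K.~Wu, \emph{On Dancer's conjecture for stable solutions with sign-changing nonlinearity}, Proc. Amer. Math. Soc. \textbf{152} (2024).

\bibitem[Men13]{Men} U.~Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. \textbf{23} (2013), 709--763.

\bibitem[Mod85]{Mod} L.~Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 679--684.

\bibitem[OAI26]{OAI} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.

\bibitem[PQS07]{PQS} P.~Pol\'a\v cik, P.~Quittner and P.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. \textbf{139} (2007), 555--579.

\bibitem[Sav09]{S} O.~Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. \textbf{169} (2009), 41--78.

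\bibitem[SZ98]{SZ} P.~Sternberg and K.~Zumbrun, \emph{Connectivity of phase boundaries in strictly convex domains}, Arch. Rational Mech. Anal. \textbf{141} (1998), 375--400.

\bibitem[TW12]{TW} Y.~Tonegawa and N.~Wickramasekera, \emph{Stable phase interfaces in the van der Waals--Cahn--Hilliard theory}, J. Reine Angew. Math. \textbf{668} (2012), 191--210.

\bibitem[Wan17]{Wan} K.~Wang, \emph{A new proof of Savin's theorem on Allen--Cahn equations}, J. Eur. Math. Soc. \textbf{19} (2017), 2997--3051.

\bibitem[WW19]{WW} K.~Wang and J.~Wei, \emph{Second order estimate on transition layers}, Adv. Math. \textbf{358} (2019), 106856.

\bibitem[Wic14]{Wic} N.~Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. \textbf{179} (2014), 843--1007.

\end{thebibliography}

\end{document}
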